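\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\X}{\mathcal X}\newcommand{\OO}{\mathcal O}\newcommand{\HH}{\mathcal H}
\newcommand{\n}{\mathfrak n}\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}\newcommand{\rr}{\mathfrak r}\newcommand{\zz}{\mathbf z}
\newcommand{\oo}{\mathfrak o}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The exact rate of mixing on nilmanifolds]
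{Resonant Coadjoint Orbits and the Exact Rate of Mixing on Nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact exponential rate at which an ergodic automorphism of a compact nilmanifold mixes smooth functions. It is half the least entropy of a nonzero rational coadjoint orbit that is periodic under the semisimple part of the automorphism. The same exponent is optimal for mixing of every order, and it is attained in partial Sobolev norms. It is never smaller than the rate obtained by Z.~J.~Wang, and can exceed that rate by an arbitrarily large factor.

For $\ZZ^\ell$-actions we prove a multiple mixing estimate valid for every time vector, with exponents independent of the order. It follows that such an action is super-exponentially mixing of all orders if and only if no nonzero element has a root of unity as an eigenvalue.
\end{abstract}
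\maketitle

\section{Introduction}

Let $\X=N/\Gamma$ be a compact nilmanifold with invariant probability measure $\varrho$, where $N$ is a simply connected nilpotent Lie group with Lie algebra $\n$. The lattice $\Gamma$ gives $\n$ a rational structure. Let $\alpha$ be an action of $\ZZ^\ell$ on $\X$ by automorphisms. For $\zz=(z_1,\dots,z_n)\in(\ZZ^\ell)^n$ and $f_1,\dots,f_n\in C^\infty(\X)$ put
\[
\mathcal C(\zz)=\int_\X\prod_{i=1}^n f_i\circ\alpha(z_i)\,d\varrho-\prod_{i=1}^n\int_\X f_i\,d\varrho .
\]
We call $\alpha$
\begin{itemize}
\item \emph{$n$-mixing at rate $\eta$} if there are $s$ and $C$ such that, for all $\zz$ and all $f_i$,
\[
|\mathcal C(\zz)|\le Ce^{-\eta\min_{i\ne j}\|z_i-z_j\|}\prod_i\|f_i\|_{C^s};
\]
\item \emph{super-exponentially $n$-mixing} if it is $n$-mixing at every rate.
\end{itemize}
This paper is about which rates occur.

\subsection{Background and previous results}

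Lind \cite{L} proved that ergodic toral automorphisms mix exponentially, and observed that the decay is super-exponential for smooth functions. On nilmanifolds, Gorodnik and Spatzier proved exponential mixing of all orders for a single ergodic automorphism \cite{GS1}. For actions whose nonzero elements are all ergodic they treated orders two and three \cite{GS2}, and B\'enard and Varj\'u \cite{BV} treated all orders. These three papers concern H\"older functions and do not aim at the best exponent. The exponent in \cite{BV} tends to zero as the order grows. Recent order-two estimates for analytic functions on tori are in \cite{Sh}.

The closest work is that of Wang \cite{W}. She calls an automorphism $a$ \emph{irrational} if no eigenvalue of $da$ is a root of unity, and \emph{rational} otherwise. By solving fractional cohomological equations she shows that irrational automorphisms are super-exponentially mixing of all orders, and that ergodic rational ones are mixing of all orders at every rate below $\rho/2$ \cite[Theorems 10.1 and 11.1]{W}. Here
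\[
\rho=\min_p\ \max_{p(\theta)=0}\big|\log|\theta|\big|,
\]
where $p$ runs over the $\QQ$-irreducible factors of the characteristic polynomial of $da$ on $\n/[\n,\n]$. In higher rank, her estimates hold on a set of time vectors of density one and degenerate near the Lyapunov hyperplanes \cite[Theorem 12.1]{W}.

To our knowledge, a finite optimal rate has been identified only in the Heisenberg setting, where the Ruelle resonances are understood \cite{Fa,FT,Fo,EC,BK}. There the automorphism acts through the metaplectic representation. In higher step the coadjoint orbits are curved, the automorphism permutes them, and it may have Jordan blocks along them. Estimates must also be summed over infinitely many orbits of different dimensions.

\subsection{Resonant forms}

Let $a$ be an ergodic automorphism and $A=da$. Write $\n=\bigoplus_\chi W_\chi$, where $W_\chi$ is the sum of the generalized eigenspaces whose eigenvalues have modulus $e^\chi$. Put $W_\pm=\bigoplus_{\pm\chi>0}W_\chi$ and $W_{\pm0}=W_\pm\oplus W_0$. There is also a rational invariant splitting $\n=\n^{(1)}\oplus\n^{(2)}$, in which $\n^{(2)}$ carries exactly the eigenvalues that are roots of unity.

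We call $\lambda\in\n^*$ \emph{resonant} if it is nonzero, rational, and vanishes on $\n^{(1)}$. With $B_\lambda(X,Y)=\lambda([X,Y])$, define
\begin{equation}\label{eq:kappa}
\kappa(\lambda)=\frac12\sum_{\chi>0}\chi\cdot\rank\big(B_\lambda|_{W_\chi\times W_{-\chi}}\big),
\qquad \kappa(a)=\min_{\lambda\text{ resonant}}\kappa(\lambda).
\end{equation}
Thus $2\kappa(\lambda)$ is the sum of the positive Lyapunov exponents on the tangent space at $\lambda$ to its coadjoint orbit. This is the entropy meant in the abstract. Resonant forms exist exactly when $a$ is rational. For irrational $a$ we set $\kappa(a)=\infty$.

\subsection{Main contributions}
\begin{enumerate}
\item \emph{The exact rate.} For every ergodic automorphism and every order, the optimal mixing exponent is $\kappa(a)$ (Theorems \ref{th:two} and \ref{th:rankone}).
\item \emph{All time vectors in higher rank.} We remove the density restriction of \cite{W} and replace the smallest Lyapunov exponent by an entropy (Theorem \ref{th:high}).
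\item \emph{A criterion.} We characterize super-exponential mixing in every rank (Corollary \ref{cor:high}).
\end{enumerate}
The better rates cost derivatives: we do not recover the explicit low Sobolev orders of \cite{W}.

\subsection{Overview of the main results}

For a subalgebra $\mathfrak h\subset\n$, let $\|\cdot\|_{\mathfrak h,s}$ be the $L^2$ Sobolev norm of order $s$ involving only derivatives along $\mathfrak h$, and let $\|\cdot\|_s=\|\cdot\|_{\n,s}$. Let $C_0^\infty(\X)$ be the space of smooth functions of mean zero.

\subsubsection{Mixing of order two}

\begin{theorem}\label{th:two}
Let $a$ be ergodic and $\kappa=\kappa(a)$.
\begin{enumerate}
\item For every finite $\eta$ with $0<\eta\le\kappa$ there are $s$ and $C$ such that
\[
|\langle f\circ a^m,g\rangle|\le Ce^{-\eta m}\|f\|_{W_{-0},s}\|g\|_{W_{+0},s}
\qquad(m\ge0,\ f,g\in C_0^\infty(\X)).
\]
If $\eta<\kappa$, then $W_{-0}$ may be replaced by $W_-$.
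\item If $\kappa<\infty$, there are $f,g\in C_0^\infty(\X)$ with
\[
\limsup_{m\to\infty}\frac1m\log|\langle f\circ a^m,g\rangle|=-\kappa .
\]
If in addition $A$ is semisimple, then for every $s$ the supremum of $|\langle f\circ a^m,g\rangle|$ over $f,g\in C_0^\infty(\X)$ with $\|f\|_s,\|g\|_s\le1$ is at least $c_se^{-\kappa m}$, where $c_s>0$.
\end{enumerate}
\end{theorem}

The endpoint $\eta=\kappa$ is allowed even when $A$ has Jordan blocks. Negative times are covered by $\kappa(a^{-1})=\kappa(a)$.

\begin{remark}(\emph{Comparison with the previous rate.})
We always have $\kappa(a)\ge\rho/2$ (Lemma \ref{le:w}). On a Heisenberg nilmanifold, \eqref{eq:kappa} gives $\kappa(a)=h_{\rm top}(a)/2$.

For an example of step three, let $u>1$ be a unit in a real quadratic field $L$ with ring of integers $\oo_L$. Let $N$ and $\Gamma$ be the groups of unipotent upper triangular $4\times4$ matrices over $L\otimes\RR$ and over $\oo_L$. Let $a$ be conjugation by $\operatorname{diag}(1,u^{-1},u^{-q-1},1)$, where $q\ge1$. The resonant forms are $X\mapsto\operatorname{Tr}_{L/\QQ}(cX_{14})$ with $c\in L^\times$. They pair the entry $12$ with $24$, and $13$ with $34$. Hence
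\[
\kappa(a)=(q+2)\log u,\qquad\text{whereas}\qquad \rho/2=\tfrac12\log u .
\]
So the ratio of the two rates is unbounded on one fixed nilmanifold.
\end{remark}

\subsubsection{Multiple mixing: rank-one actions}

\begin{theorem}\label{th:rankone}
Let $a$ be ergodic and $n\ge2$. Then $a$ is $n$-mixing at every rate $\eta<\kappa(a)$, with $s$ independent of $n$, and at no rate $\eta>\kappa(a)$. If $\kappa(a)<\infty$ and $A|_{W_0}$ is semisimple, the rate $\kappa(a)$ is attained.
\end{theorem}

\subsubsection{Multiple mixing: higher-rank actions}

The joint eigenvalues of $d\alpha$ are characters $\theta$ of $\ZZ^\ell$ whose values are algebraic units. We call them \emph{eigencharacters}. Let $h$ be the absolute logarithmic Weil height, and put
\[
d_\theta=\min_{q\ge1}\,[\QQ(\theta(q\ZZ^\ell)):\QQ],\qquad h_\theta(z)=d_\theta\,h(\theta(z)).
\]
If $L=\QQ(\theta(q\ZZ^\ell))$ has degree $d_\theta$ and $z\in q\ZZ^\ell$, then
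\begin{equation}\label{eq:entropy}
h_\theta(z)=\sum_{\varsigma:L\to\CC}\log^+|\varsigma\theta(z)|=\frac12\sum_{\varsigma:L\to\CC}\big|\log|\varsigma\theta(z)|\big| .
\end{equation}
So $h_\theta$ is a seminorm, and is the entropy on an irreducible rational subquotient of $\n$. Define
\[
\Theta(\zz)=\min\{h_\theta(z_i-z_j):\ i\ne j,\ \theta\text{ an eigencharacter of infinite order}\}.
\]
Define $\Theta_1(\zz)\ge\Theta(\zz)$ in the same way, using only the eigencharacters of $\n/[\n,\n]$. Put $\delta=1$ if some eigencharacter has finite order, and $\delta=0$ otherwise.

\begin{theorem}\label{th:high}
Suppose that some $\alpha(z)$ is ergodic. For all $n\ge2$ and $r,\epsilon>0$ there are $s$ and $C$ such that, for every $\zz\in(\ZZ^\ell)^n$ and all $f_i\in C^\infty(\X)$,
\[
|\mathcal C(\zz)|\le C\Big(e^{-r\Theta(\zz)}+\delta\,e^{-(\frac12-\epsilon)\Theta_1(\zz)}\Big)\prod_i\|f_i\|_{C^s}.
\]
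\end{theorem}

\begin{corollary}\label{cor:high}
\begin{enumerate}
\item The following are equivalent: $\alpha$ is super-exponentially $n$-mixing for every $n$; $\alpha$ is super-exponentially $2$-mixing; no $d\alpha(z)$ with $z\ne0$ has a root of unity as an eigenvalue.
\item Suppose that some $\alpha(z)$ is ergodic and that each eigencharacter is injective or of finite order. Then the term $e^{-r\Theta(\zz)}$ can be absorbed, leaving
$|\mathcal C(\zz)|\le Ce^{-(\frac12-\epsilon)\Theta_1(\zz)}\prod_i\|f_i\|_{C^s}$.
In particular, $\alpha$ is $n$-mixing at a positive rate independent of $n$.
\end{enumerate}
\end{corollary}

\begin{remark}(\emph{Comparison with previous results.})
By \eqref{eq:entropy} and Kronecker's theorem, $\Theta(\zz)$ is at least the minimum of $|\chi(z_i-z_j)|$ over $i\ne j$ and the nonzero Lyapunov functionals $\chi$. That minimum governs the exponents in \cite[Theorem 12.1]{W}, so ours are at least as large. They also remain uniform across a Lyapunov hyperplane, away from the zeros of the seminorms $h_\theta$. As in \cite{BV}, the constant $C$ in Theorem \ref{th:high} is ineffective. The order $s$ depends on $n$.
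\end{remark}

\begin{remark}(\emph{Sharpness.})
Let $\X$ be a Heisenberg nilmanifold. Suppose that every finite index subgroup of $\ZZ^\ell$ acts faithfully and $\QQ$-irreducibly on $\n/[\n,\n]$. Then $h_\theta(z)=h_{\rm top}(\alpha(z))=2\kappa(\alpha(z))$ for all $\theta$ of infinite order and all $z\neq0$. By Theorem \ref{th:rankone}, the coefficient $\frac12$ cannot be increased for such an action, whatever $n$ is. We do not claim that Theorem \ref{th:high} is optimal for every action.
\end{remark}

\section{Proof strategy and sources of the ideas}

\subsection{Order two}
The automorphism permutes the isotypic components of $L^2(\X)$, which are indexed by coadjoint orbits. An orbit without a resonant form escapes to infinity exponentially fast (Proposition \ref{pr:escape}), so it contributes super-exponentially little. This is a nonlinear version of Lind's argument on tori \cite{L}.

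On an orbit with a resonant form we carry Kirillov's reduction to the end. Each step removes two dual directions and gains the square root of one dilation factor (Proposition \ref{pr:coeff}). The first step is the model used by Flaminio and Forni \cite{FF} and by Wang \cite{W}. Heights keep the constants in all the steps polynomial in the size of the orbit. Decay of matrix coefficients along stabilizers of irreducible representations was used earlier, for spectral gap questions, by Bekka and Guivarc'h \cite{BG}.

\subsection{Higher orders}
In rank one we use Wang's observation that an order-two estimate in partial norms propagates to all orders. In higher rank we descend the central series, as in \cite{W}. The unit equation theorem of \cite{BV} disposes of the central frequencies that move. For the others, Fourier expansion and van der Corput differencing, in the manner of Green and Tao \cite{GT}, lead to a lattice point count. We bound it by applying the unit equation theorem to a rational subspace and also to its annihilator. Each of the two bounds deteriorates with $n$, but their combination does not.

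\section{Notation and preparatory steps}

\subsection{Basic notation}
Let $D=\dim\n$, let $\n=\n_1\supset\dots\supset\n_k\supset\n_{k+1}=0$ be the descending central series with $\n_k\neq0$, and let $N_j=\exp\n_j$. We use the same letter for an automorphism of $\n$ and the corresponding automorphism of $N$. By Parry's criterion \cite{P}, $a$ is ergodic exactly when $A$ has no root of unity as an eigenvalue on $\n/\n_2$.

Constants $C$ may change from line to line. They depend on the action and on fixed parameters such as $n,s,\eta,\epsilon$. They never depend on times, functions, or orbits.

Write $A=SA_u$ for the Jordan decomposition, with $S$ semisimple and $A_u$ unipotent. Both are rational. Let $A_h$ act by $e^\chi$ on $W_\chi$, and let $A_e=SA_h^{-1}$. These are commuting automorphisms of $\n$. The powers of $A_e$ are bounded, and we fix an $A_e$-invariant inner product on $\n$.

\subsection{Heights}
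Fix a rational basis of $\n$ and a Galois number field $K\subset\CC$ containing the eigenvalues of the action. Let $R\ge2$. A vector or linear form has \emph{height at most $R$} if its coordinates $x$ lie in $K$ and satisfy $e^{h(x)}\le R$. A subspace has height at most $R$ if it has a basis of such vectors. We use two elementary facts.
\begin{itemize}
\item[(H1)] Boundedly many field operations turn numbers of height at most $R$ into numbers of height at most $R^C$. In particular, Gaussian elimination gives kernels, echelon bases, and solutions of solvable linear systems of height at most $R^C$.
\item[(H2)] A nonzero $x\in K$ of height at most $R$ satisfies $R^{-C}\le|x|\le R^C$.
\end{itemize}

\subsection{An adapted flag}
Triangularize $A_u$ on each Lyapunov subspace of $\n_k,\ \n_{k-1}/\n_k,\dots,\n_1/\n_2$, in this order. This gives a basis $e_j\in W_{\chi_j}$, $1\le j\le D$, defined over $K\cap\RR$, such that the spaces $\g_j=\operatorname{span}(e_1,\dots,e_j)$ satisfy
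\[
[\n,\g_j]\subset\g_{j-1},\qquad A_ue_j\in e_j+\g_{j-1}.
\]
Call an automorphism $\Phi$ of $\n$ \emph{$m$-admissible} if $\Phi e_j\in e^{m\chi_j}e_j+\g_{j-1}$ for all $j$. Then $(A_hA_u)^m$ is $m$-admissible, and composition with an inner automorphism preserves $m$-admissibility.

For a subspace $\p$ let $J(\p)=\{j:\p\cap\g_j\ne\p\cap\g_{j-1}\}$. The reduced echelon basis of $\p$ consists of vectors $p_j\in e_j+\g_{j-1}$, $j\in J(\p)$. If $\p$ is a subalgebra, $\lambda\in\n^*$, and $\rr$ is the radical of $B_\lambda|_{\p\times\p}$, set
\[
w(\p,\lambda)=\frac14\sum_{j\in J(\p)\setminus J(\rr)}|\chi_j| .
\]

\begin{lemma}\label{le:w}
If $\lambda$ is resonant and $\lambda'$ lies in its coadjoint orbit, then $w(\n,\lambda')=\kappa(\lambda)\ge\rho/2$.
\end{lemma}

\begin{proof}
Inner automorphisms preserve the flag, so $w(\n,\lambda')=w(\n,\lambda)$. Since $\lambda$ vanishes on $W_+\oplus W_-$, we have $B_\lambda(W_\chi,W_{\chi'})=0$ unless $\chi+\chi'=0$. So the radical $\rr$ is the sum of the spaces $\rr\cap W_\chi$, and the multiplicity of $\chi$ in $\n/\rr$ is $\rank(B_\lambda|_{W_\chi\times W_{-\chi}})$. This is symmetric in $\chi$, which gives the equality.

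By ergodicity $\n^{(2)}\subset\n_2$, so $B_\lambda\ne0$ and $\rr$ is a proper subalgebra. As $\n$ is nilpotent, $\n/(\rr+\n_2)\ne0$. This is a rational quotient of $\n/\n_2$ on which some power $S^q$ acts. Its eigenvalues therefore include $\theta^q$ for all roots $\theta$ of one of the polynomials $p$ in the definition of $\rho$. Hence $2\kappa(\lambda)\ge\rho$.
\end{proof}

\section{Preliminaries on unitary representations}

\subsection{Sobolev norms and the orbit method}
Let $\p\subset\n$ be a subalgebra and $\sigma$ a unitary representation of $P=\exp\p$. Put
\[
\|v\|_{\sigma,s}^2=\sum_{l\le s}\ \sum_{Z_1,\dots,Z_l}\|d\sigma(Z_1)\cdots d\sigma(Z_l)v\|^2,
\]
where each $Z_i$ runs over an orthonormal basis of $\p$. The choice of that basis does not matter. The norms on $\X$ are those of the regular representation $\Pi(g)f(x)=f(g^{-1}x)$ and its restrictions. With $Uf=f\circ a$ we have
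\begin{equation}\label{eq:U}
\Pi(g)U^m=U^m\Pi(A^mg).
\end{equation}

We use Kirillov's theory as presented in \cite[Chapters 2 and 4]{CG}. Irreducible unitary representations of $P$ correspond bijectively to coadjoint orbits in $\p^*$. Let $\sigma_{\p,\lambda}$ be the one attached to $\lambda|_\p$. It is induced from the character $e^{2\pi i\lambda}$ of any polarizing subgroup. It follows that $\sigma_{\p,\lambda}\circ\Phi\cong\sigma_{\Phi^{-1}\p,\lambda\circ\Phi}$, and that an ideal of $\p$ contained in the radical acts by the scalars $2\pi i\lambda$.

\subsection{One step of Kirillov's reduction}\label{sec:step}
Let $\sigma$ be a finite multiple of $\sigma_{\p,\lambda}$, and suppose that the radical $\rr$ of $B_\lambda|_{\p\times\p}$ is not $\p$. Let $i$ be the least index with $\p\cap\g_i\not\subset\rr$, and set
\[
Y=p_i,\qquad \q=\{Z\in\p:B_\lambda(Z,Y)=0\}.
\]
Let $j$ be the least index with $\p\cap\g_j\not\subset\q$, and set
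\[
X=p_j,\qquad b=B_\lambda(X,Y)\ne0 .
\]
We have $[\p,Y]\subset\p\cap\g_{i-1}\subset\rr$. By the Jacobi identity $[\p,\p]\subset\q$, so $\q$ is an ideal of codimension one. The radical of $B_\lambda|_{\q\times\q}$ is $\rr\oplus\RR Y$. Since $J(\q)=J(\p)\setminus\{j\}$ and $J(\rr\oplus\RR Y)=J(\rr)\sqcup\{i\}$,
\begin{equation}\label{eq:w}
w(\p,\lambda)=w(\q,\lambda)+\tfrac14(|\chi_i|+|\chi_j|).
\end{equation}

By dimension, a polarization of $\lambda|_\q$ also polarizes $\lambda|_\p$. Hence $\sigma=\operatorname{Ind}_Q^P\tau$, where $Q=\exp\q$ and $\tau$ is a finite multiple of $\sigma_{\q,\lambda}$. We realize $\sigma$ by left translation on functions satisfying $v(pq)=\tau(q)^{-1}v(p)$. We write $v(x)=v(\exp xX)$, so that $\|v\|^2=\int_\RR\|v(x)\|^2dx$. The smooth vectors are the Schwartz functions with values in the smooth vectors of $\tau$. On them,
\begin{equation}\label{eq:model}
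\begin{gathered}
d\sigma(X)=-\partial_x,\qquad (d\sigma(Z)v)(x)=d\tau(e^{-x\ad X}Z)v(x)\quad(Z\in\q),\\
d\sigma(Y)=2\pi \sqrt{-1}\,(\lambda(Y)-bx).
\end{gathered}
\end{equation}
The last formula holds because the ideal $\p\cap\g_i$ acts in $\tau$ by scalars.

\begin{lemma}\label{le:fibre}
If $\p$ and $\lambda$ have height at most $R$, then $\q,X,Y,b$ have height at most $R^C$, and smooth vectors satisfy
\[
\sup_x\|v(x)\|_{\tau,s}+\int_\RR\|v(x)\|_{\tau,s}\,dx\le R^C\|v\|_{\sigma,Ds+1}.
\]
\end{lemma}

\begin{proof}
The first assertion is (H1). By \eqref{eq:model} and (H2), the operators $\partial_x$ and $x$ come from elements of the enveloping algebra of $\p$ with degree one and coefficients at most $R^C$. For a unit vector $Z\in\q$, the pointwise action of $d\tau(Z)$ equals $\sum_{l<D}\frac{x^l}{l!}d\sigma((\ad X)^lZ)$. This has degree at most $D$ and coefficients at most $R^C$. Therefore
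\[
\int_\RR\Big((1+x^2)\|v(x)\|_{\tau,s}^2+\|\partial_xv(x)\|_{\tau,s}^2\Big)dx\le R^C\|v\|^2_{\sigma,Ds+1}.
\]
Now apply the one-dimensional Sobolev inequality and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The decomposition of $L^2(\X)$}\label{sec:dec}
Write $L^2(\X)=\bigoplus_\OO\HH_\OO$ for the isotypic decomposition, indexed by coadjoint orbits. The multiplicities are finite, $\HH_{\{0\}}$ consists of the constants, and the decomposition is orthogonal for every $\|\cdot\|_s$. By \eqref{eq:U}, $U^m\HH_\OO=\HH_{\OO\circ A^m}$.

We need two theorems of Moore \cite{M}. First, there are lattices $\Gamma'\subset\Gamma\subset\Gamma''$ whose logarithms are additive lattices in $\n$. Second, for a lattice $\Gamma_0$ with this property, $\OO$ occurs in $L^2(N/\Gamma_0)$ if and only if it meets the dual lattice of $\log\Gamma_0$. Taking $\Gamma_0=\Gamma''$, we see that every rational form has a positive integer multiple whose orbit occurs in $L^2(\X)$.

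Put $|\OO|=2+\dist(0,\OO)$.

\begin{lemma}\label{le:size}
If $\HH_\OO\ne0$, then $\OO$ contains a rational form of height at most $C|\OO|$. Moreover, $|\OO|^l\|f\|_s\le C\|f\|_{s+l}$ for smooth $f\in\HH_\OO$ and integers $s,l\geq0$.
\end{lemma}

\begin{proof}
Let $\lambda\in\OO$ lie in the dual lattice of $\log\Gamma'$. That lattice is $\Gamma'$-invariant. The point of $\OO$ closest to $0$ is $\Ad^*(\omega\gamma)\lambda$, with $\gamma\in\Gamma'$ and $\omega$ in a fixed compact set. So $\Ad^*(\gamma)\lambda$ is a lattice point of norm at most $C|\OO|$.

For the second assertion it suffices to prove the following. If $\sigma$ is a finite multiple of $\sigma_{\p,\lambda}$, with orbit $\OO\subset\p^*$, then
\[
\sum_Z\|d\sigma(Z)v\|^2\ge4\pi^2\dist(0,\OO)^2\|v\|^2,
\]
where $Z$ runs over an orthonormal basis of $\p$. If $\rr=\p$, equality holds. Otherwise we use \S\ref{sec:step} and induct on $\dim\p$. On $\p$ we have $\lambda\circ e^{y\ad Y}=\lambda-yB_\lambda(\cdot,Y)$, so $\OO+\q^\perp=\OO$. Thus the restriction to $\q$ of any point of $\OO$ has norm at least $\dist(0,\OO)$. The orbit of $\tau\circ e^{-x\ad X}$ consists of such restrictions. Apply the inductive hypothesis to $v(x)$ in this representation, and integrate in $x$ using \eqref{eq:model}.
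\end{proof}

\section{Study of a single coadjoint orbit}

\subsection{Main results}

\begin{proposition}\label{pr:escape}
Assume that no root of unity other than $1$ is an eigenvalue of $A$. Let $m\ge0$, and suppose that the orbits $\OO$ and $\OO\circ A^m$ both contain rational forms of height at most $R$. Then either $\OO$ contains a rational form fixed by $S$, or $e^m\le R^C$.
\end{proposition}

\begin{proposition}\label{pr:coeff}
There are $s$ and $C$ with the following property. Let the subalgebras $\p,\p'$ and the forms $\lambda,\lambda'\in\n^*$ have height at most $R$. Let $m\geq0$, and let $\Phi$ be $m$-admissible with $\Phi\p'=\p$. Suppose that $\sigma$ is a finite multiple of $\sigma_{\p,\lambda}$ and that $\sigma\circ\Phi$ is a multiple of $\sigma_{\p',\lambda'}$. Then all smooth vectors $v,v'$ satisfy
\[
|\langle v,v'\rangle|\le R^Ce^{-m\,w(\p,\lambda)}\|v\|_{\sigma,s}\|v'\|_{\sigma\circ\Phi,s}.
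\]
\end{proposition}

No bound is assumed on the off-diagonal entries of $\Phi$. This makes the induction possible, and it is why Jordan blocks cost nothing.

\subsection{Proof of Proposition \ref{pr:escape}}
The orbit $\OO\circ S^m=(\OO\circ A^m)\circ A_u^{-m}$ contains a rational form of height at most $R_1^C$, where $R_1=(m+1)R$. An inequality $e^m\le R_1^C$ implies $e^m\le R^{C'}$. We show by descending induction on $j$ that, unless such an inequality holds, the following is true.
\begin{quote}
$(*_j)$ There are rational $\lambda\in\OO$ and $\lambda'\in\OO\circ S^m$, of height at most $R_1^C$, whose restrictions to $\n_j$ are equal and fixed by $S$.
\end{quote}
The statement $(*_{k+1})$ is clear, and $(*_1)$ proves the proposition.

Assume $(*_j)$ with $j\ge2$. Let $\mu$ be the common restriction to $\n_j$, and let $\nu,\nu'$ be the restrictions of $\lambda,\lambda'$ to $\n_{j-1}$. Since $N$ acts unipotently, the stabilizer of $\mu$ is $\exp\mathfrak s$, where $\mathfrak s=\{Z:\mu([Z,\n_j])=0\}$. For $Z\in\mathfrak s$ put $\beta(Z)=\mu([Z,\cdot\,])\in\n_{j-1}^*$. Every extension $\tilde\nu$ of $\mu$ to $\n_{j-1}$ satisfies
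\begin{equation}\label{eq:shift}
\tilde\nu\circ e^{\ad Z}=\tilde\nu+\beta(Z)\qquad(Z\in\mathfrak s).
\end{equation}
The space $T=\beta(\mathfrak s)$ and its annihilator $T^\perp\subset\n_{j-1}$ are rational and $S$-invariant, and have height at most $R_1^C$. The forms $\lambda\circ S^m$ and $\lambda'$ lie in one orbit and both restrict to $\mu$. So \eqref{eq:shift} gives
\begin{equation}\label{eq:T}
\nu\circ S^m-\nu'\in T .
\end{equation}

\emph{Case 1: $\nu$ is nonzero on an eigenspace of $S$ in $T^\perp\otimes\CC$ with eigenvalue $\theta\ne1$.}
The same is then true for every Galois conjugate of $\theta$. Since $\theta$ is an algebraic unit and not a root of unity, Kronecker's theorem lets us assume $|\theta|>1$. By (H1), the eigenspace contains a vector $Y$ of height at most $R_1^C$ with $\nu(Y)\ne0$. By \eqref{eq:T}, $\theta^m\nu(Y)=\nu'(Y)$. Now (H2) gives $e^m\le R_1^C$.

\emph{Case 2: there is no such eigenspace.}
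Let $\nu_0$ be the composition of $\nu$ with the spectral projection onto $\ker(S-1)$. It is rational and fixed by $S$. The form $\nu_0-\nu$ vanishes on $T^\perp$, so it lies in $T$. By \eqref{eq:T}, so does
\[
\nu_0-\nu'=(\nu_0-\nu)\circ S^m+(\nu\circ S^m-\nu').
\]
By (H1), there are rational $Z,Z'\in\mathfrak s$ of height at most $R_1^C$ with $\beta(Z)=\nu_0-\nu$ and $\beta(Z')=\nu_0-\nu'$. By \eqref{eq:shift}, the forms $\lambda\circ e^{\ad Z}$ and $\lambda'\circ e^{\ad Z'}$ satisfy $(*_{j-1})$. \qed

\subsection{Proof of Proposition \ref{pr:coeff}}
We induct on $\dim\p$. There are at most $D$ steps, so $s$ and $C$ may grow at each one. If $B_\lambda$ vanishes on $\p\times\p$, then $w(\p,\lambda)=0$ and the claim is the Cauchy--Schwarz inequality. Otherwise apply \S\ref{sec:step} to $(\p,\lambda)$ and to $(\p',\lambda')$, marking the second set of data with primes.

\emph{Step 1: comparison of the data.}
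By the orbit method there is $g\in P$ such that $\lambda'=\lambda\circ\Psi$ on $\p'$, where $\Psi=\Ad(g)\Phi$. Since $\Psi$ is $m$-admissible, we have $i'=i$, $j'=j$, $\Psi\q'=\q$, and
\[
\Psi Y'\in e^{m\chi_i}Y+\rr,\qquad \Psi X'\in e^{m\chi_j}X+\q .
\]
Hence $b'=e^{m(\chi_i+\chi_j)}b$. By (H2), $e^{m|\chi_i+\chi_j|}\le R^C$, and therefore
\begin{equation}\label{eq:pair}
e^{-m|\chi_j|/2}\le R^Ce^{-m(|\chi_i|+|\chi_j|)/4}.
\end{equation}

\emph{Step 2: comparison of the models.}
Put $t=e^{m\chi_j}$ and $\tau'=\tau\circ\Psi$. Then $\tau'$ is a multiple of $\sigma_{\q',\lambda'}$. Define
\[
\tilde v(p')=t^{1/2}v'(\Phi(p')g^{-1})\qquad(p'\in P').
\]
Then $\tilde v(p'q')=\tau'(q')^{-1}\tilde v(p')$ for $q'\in Q'$. Computing in $P/Q\cong\RR$, we find
$\Phi(\exp xX')g^{-1}=\exp((tx+c)X)\,q_x$, with $c$ constant and $q_x\in Q$. Thus
\[
\tau(q_x)\tilde v(x)=t^{1/2}v'(tx+c).
\]
So $v'\mapsto\tilde v$ is a unitary equivalence from $\sigma\circ\Phi$ to $\operatorname{Ind}_{Q'}^{P'}\tau'$, and
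\[
\langle v,v'\rangle=t^{1/2}\int_\RR\big\langle v(tx+c),\,\tau(q_x)\tilde v(x)\big\rangle\,dx .
\]

\emph{Step 3: the estimate.}
The automorphism $\Phi_x=\Ad(q_x)\Psi$ is $m$-admissible and maps $\q'$ onto $\q$. The operator $\tau(q_x)$ is a unitary equivalence from $\tau'$ to $\tau\circ\Phi_x$. The inductive hypothesis, applied with $\Phi_x$ for each $x$, gives
\[
|\langle v,v'\rangle|\le R^Ce^{-m\,w(\q,\lambda)}\;t^{1/2}\int_\RR\|v(tx+c)\|_{\tau,s}\|\tilde v(x)\|_{\tau',s}\,dx .
\]
Bound one factor of the integrand by its supremum and integrate the other. By Lemma \ref{le:fibre}, the integral is at most
\[
R^C\min(1,t^{-1})\|v\|_{\sigma,Ds+1}\|v'\|_{\sigma\circ\Phi,Ds+1}.
\]
Since $t^{1/2}\min(1,t^{-1})=e^{-m|\chi_j|/2}$, the claim follows from \eqref{eq:pair} and \eqref{eq:w}. \qed

\section{The exact rate of order-$2$ mixing}

This section proves Theorem \ref{th:two}.

\subsection{The upper bound in full Sobolev norms}
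We first show that for finite $\eta$ with $0<\eta\le\kappa$ there is $s$ such that
\begin{equation}\label{eq:full}
|\langle U^mf,g\rangle|\le Ce^{-\eta m}\|f\|_s\|g\|_s\qquad(m\geq0,\ f,g\in C_0^\infty(\X)).
\end{equation}
We have $\kappa(a^q)=q\kappa(a)$, and $U$ is bounded for each $\|\cdot\|_s$. So we may replace $a$ by a power and assume the eigenvalue hypothesis of Proposition \ref{pr:escape}. The resonant forms are then exactly the nonzero rational forms fixed by $S$.

With $\OO'=\OO\circ A^m$ we have
\[
\langle U^mf,g\rangle=\sum_{\OO\ne\{0\}}\langle f_\OO,U^{-m}g_{\OO'}\rangle .
\]
Fix an orbit $\OO$ that occurs. By Lemma \ref{le:size}, there are rational $\lambda\in\OO$ and $\lambda'\in\OO'$ of height at most $R=C|\OO||\OO'|$. We claim that
\begin{equation}\label{eq:term}
|\langle f_\OO,U^{-m}g_{\OO'}\rangle|\le R^Ce^{-\eta m}\|f_\OO\|_{s}\|g_{\OO'}\|_{s}.
\end{equation}
If $\OO$ contains no resonant form, then $1\le R^Ce^{-\eta m}$ by Proposition \ref{pr:escape}, and \eqref{eq:term} follows from the Cauchy--Schwarz inequality.

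Suppose that $\OO$ contains a resonant form. This form is fixed by $S$ and by $A_h$, hence by $A_e$. So the representation $\sigma=\Pi\circ A_e^m$ on $\HH_\OO$ is a multiple of $\sigma_{\n,\lambda}$. It has the same Sobolev norms as $\Pi$, because $A_e$ is an isometry. For $\Phi=(A_hA_u)^m$, \eqref{eq:U} gives $\sigma\circ\Phi=U^{-m}\Pi U^m$. This is a multiple of $\sigma_{\n,\lambda'}$, and $\|U^{-m}g_{\OO'}\|_{\sigma\circ\Phi,s}=\|g_{\OO'}\|_s$. By Lemma \ref{le:w}, $w(\n,\lambda)\ge\kappa\ge\eta$. So \eqref{eq:term} follows from Proposition \ref{pr:coeff}.

By Lemma \ref{le:size}, the factor $R^C$ in \eqref{eq:term} is absorbed by increasing $s$. The map $\OO\mapsto\OO'$ is injective, so summing with the Cauchy--Schwarz inequality gives \eqref{eq:full}.

\subsection{Partial Sobolev norms}

\begin{lemma}\label{le:smooth}
Let $\n=\mathfrak h\oplus\mathfrak k$ be a vector space splitting into $A$-invariant subalgebras, let $p\ge1$ be an integer, and let $0<t\le1$. There is a self-adjoint operator $\mathcal M$ preserving $C_0^\infty(\X)$ such that, for all $s$ and all $m\in\ZZ$,
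\[
\|\mathcal Mf\|_s\le Ct^{-s}\|f\|_{\mathfrak k,s},\qquad
\|(1-\mathcal M)U^mf\|\le C\big(t\,\|A^m|_{\mathfrak h}\|\big)^p\|f\|_{\mathfrak h,p},
\]
with $C$ independent of $t$.
\end{lemma}

\begin{proof}
Choose a real even $\varphi\in C_c^\infty(\mathfrak h)$ with integral $1$ and vanishing moments of orders $1,\dots,p-1$. Put $\mathcal M=\int\varphi(Y)\Pi(\exp tY)\,dY$. Taylor's formula bounds $\|(1-\mathcal M)v\|$ by $Ct^p\sup\|Y^pv\|$, the supremum being over unit vectors $Y\in\mathfrak h$. With \eqref{eq:U}, this gives the second estimate.

Let $\mathcal P$ be an element of degree at most $s$ in the enveloping algebra of $\n$, and let $y\in\exp\mathfrak h$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal P\Pi(y)f=\Pi(y)(\Ad(y^{-1})\mathcal P)f$ is a finite sum of terms $c(y)\Pi(y)\mathcal P_1\mathcal P_2f$. Here $c$ is a polynomial, and $\mathcal P_1,\mathcal P_2$ have degree at most $s$ and involve only $\mathfrak h$ and only $\mathfrak k$, respectively. The vector $\Pi(y)\mathcal P_1\mathcal P_2f$ is a left-invariant derivative of $y\mapsto\Pi(y)\mathcal P_2f$. Integration by parts on $\exp\mathfrak h$ moves this derivative onto the rescaled kernel, at a cost of at most $Ct^{-s}$. This gives the first estimate.
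\end{proof}

Choose $\chi_*>0$ smaller than every nonzero $|\chi_j|$, and enlarge $s$ in \eqref{eq:full} so that $s\chi_*\ge\eta$. Apply the lemma with $(\mathfrak h,\mathfrak k)=(W_-,W_{+0})$, $t=1$ and $p=s$. The identity
$\langle U^mf,g\rangle=\langle U^mf,\mathcal Mg\rangle+\langle(1-\mathcal M)U^mf,g\rangle$
and \eqref{eq:full} give
\begin{equation}\label{eq:half}
|\langle U^mf,g\rangle|\le Ce^{-\eta m}\|f\|_s\|g\|_{W_{+0},s}.
\end{equation}
Next take $(\mathfrak h,\mathfrak k)=(W_+,W_{-0})$, $t=1$ and $p=s$. Then \eqref{eq:half} and
\begin{equation}\label{eq:split}
\langle U^mf,g\rangle=\langle U^m\mathcal Mf,g\rangle+\langle f,(1-\mathcal M)U^{-m}g\rangle
\end{equation}
give the first assertion of part (1).

If $\eta<\kappa$, use \eqref{eq:half} with a finite rate $\eta'\in(\eta,\kappa]$ and its order $s$, and put $\epsilon=(\eta'-\eta)/s$. Take $(\mathfrak h,\mathfrak k)=(W_{+0},W_-)$, $t=e^{-\epsilon m}$ and $p>\eta/\epsilon$. The first term in \eqref{eq:split} is at most $Ce^{-\eta m}\|f\|_{W_-,s}\|g\|_{W_{+0},s}$. Since $A^{-m}|_{W_{+0}}$ grows at most polynomially, the second is at most $Ce^{-\eta m}\|f\|\,\|g\|_{W_{+0},p}$. This proves part (1).

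\subsection{The lower bound}
Let $\lambda$ be resonant with $\kappa(\lambda)=\kappa$. By \S\ref{sec:dec}, after multiplying $\lambda$ by an integer we may assume that $\sigma_{\n,\lambda}$ occurs in $L^2(\X)$.

We claim that for every $A_h$-invariant subalgebra $\p$, the representation $\sigma=\sigma_{\p,\lambda}$ admits a unitary operator $T$ and a smooth unit vector $v$ such that
\[
\sigma(g)T=T\sigma(A_hg),\qquad \langle T^mv,v\rangle\ge e^{-m\,w(\p,\lambda)}\quad(m\ge0).
\]
If $\sigma$ is a character, take $T=1$, using $\lambda\circ A_h=\lambda$. Otherwise use \S\ref{sec:step}. The reduced echelon basis of $\p$ consists of eigenvectors of $A_h$. So $\q$ is $A_h$-invariant, and $b\ne0$ forces $\chi_i=-\chi_j$. Let $T_0$ and $v_0$ be given for $\q$ by induction, and put
\[
(T\phi)(x)=e^{\chi_j/2}\,T_0\,\phi(e^{\chi_j}x),\qquad v(x)=2^{1/4}e^{-\pi x^2}v_0 .
\]
The intertwining relation follows from \eqref{eq:model}. A Gaussian integral gives
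\[
\langle T^mv,v\rangle=(\cosh m\chi_j)^{-1/2}\langle T_0^mv_0,v_0\rangle\ge e^{-m|\chi_j|/2}e^{-m\,w(\q,\lambda)} .
\]
By \eqref{eq:w}, this proves the claim.

Take $\p=\n$ and realize $\sigma$ inside $L^2(\X)$. Then $v$ and $f_m=U^{-m}T^mv$ lie in $C_0^\infty(\X)$. By Lemma \ref{le:w},
\[
\langle U^mf_m,v\rangle\ge e^{-\kappa m}.
\]
Also $\Pi(g)f_m=U^{-m}T^m\Pi((A_eA_u)^{-m}g)v$. Hence $\|f_m\|_s\le C(1+m)^{Ds}$ in general, and $\|f_m\|_s\le C$ if $A$ is semisimple. This proves the last assertion of part (2).

It also shows that the functionals $f\mapsto e^{\kappa m+\sqrt m}\langle U^mf,v\rangle$ are not equicontinuous on the Fr\'echet space $C_0^\infty(\X)$. By the Banach--Steinhaus theorem they are unbounded at some $f$. For this $f$ and $g=v$, the upper limit in part (2) is at least $-\kappa$. By part (1) it equals $-\kappa$. \qed

\section{Higher order mixing for rank-one actions}

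We prove Theorem \ref{th:rankone} by the block decomposition of \cite[\S11]{W}. Order the times so that $z_1\le\dots\le z_n$, and put $F=\prod_{i\ge2}f_i\circ a^{z_i-z_2}$. The nonnegative powers of $A$ are bounded on $W_-$. By \eqref{eq:U} and the Leibniz rule,
\[
\|F\|_{W_-,s}\le C\prod_{i\ge2}\|f_i\|_{C^s}.
\]
If $A|_{W_0}$ is semisimple, the same holds with $W_{-0}$ in place of $W_-$. Subtracting means does not increase these norms. So, for the rates $\eta$ claimed, Theorem \ref{th:two}(1) gives
\[
\Big|\int_\X\prod_{i=1}^n f_i\circ a^{z_i}\,d\varrho-\int_\X f_1\,d\varrho\int_\X F\,d\varrho\Big|\le Ce^{-\eta(z_2-z_1)}\prod_{i=1}^n\|f_i\|_{C^s}.
\]
Induction on $n$ gives the upper bound, with the same $s$ at every order.

Conversely, take $f_3=\dots=f_n=1$ and $z_i=(i-1)m$. Then $\mathcal C(\zz)$ is an order-two correlation at time $m$, and Theorem \ref{th:two}(2) excludes every rate above $\kappa(a)$. \qed

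\section{Higher order mixing for higher-rank actions}

\subsection{Notation and basic facts}
Let $L$ be a number field of degree $d$ with ring of integers $\oo_L$, and put $L_\RR=L\otimes\RR$. For $y\in L_\RR^n$ let $\|y\|=\max_{i,\varsigma}|\varsigma y_i|$, where $\varsigma$ runs over the $d$ embeddings of $L$ in $\CC$. For a tuple $u=(u_1,\dots,u_n)$ of units and $I\subset\{1,\dots,n\}$, put
\[
h_I(u)=\frac1d\sum_\varsigma\max_{i\in I}\log|\varsigma u_i|,\qquad
\mu(u)=\min_{|I|\ge2}\frac{h_I(u)}{|I|-1},\qquad h_0(u)=\min_{i\ne j}h(u_i/u_j).
\]
The number $h_I(u)$ increases with $I$, and $h_{\{i,j\}}(u)=h(u_i/u_j)$. Hence $\mu(u)\ge h_0(u)/(n-1)$.

The next theorem is a consequence of Schmidt's subspace theorem. Its authors attribute it in essence to Evertse.

\begin{theorem}[{\cite[Theorem 3.1]{BV}}]\label{th:unit}
For every $L$, $n\ge2$ and $\epsilon>0$ there is $c>0$ with the following property. If $u$ is a tuple of units, $0\ne y\in\oo_L^n$, and $\sum_iy_iu_i=0$, then $\|y\|\ge ce^{(1-\epsilon)\mu(u)}$.
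\end{theorem}

The following inequality removes the dependence on $n$ from our exponents. It is proved in Appendix \ref{app}.

\begin{lemma}\label{le:mu}
If $h_0(u)>0$, then $\dfrac1{\mu(u)}+\dfrac1{\mu(u^{-1})}\le\dfrac n{h_0(u)}$.
\end{lemma}

\subsection{A lattice point count}

\begin{lemma}\label{le:count}
Fix $L$, $n\ge2$, $0<\epsilon<1$ and $C_0>0$. Let $u$ be a tuple of units. Let $c_1,\dots,c_n\in\oo_L$ be nonzero, with $\sum_ic_i=0$ and $\|(c_i)\|\le M$, where $M\ge2$. Let $\mathcal E$ be the set of $x\in L_\RR/\oo_L$ for which there are $m_1,\dots,m_n\in\oo_L$ with
\[
\sum_ic_im_i=0,\qquad \|u_i(x+m_i)\|\le C_0\quad(1\le i\le n).
\]
Then $\mathcal E$ has Haar measure at most $M^Ce^{-(1-\epsilon)d\,h_0(u)}$.
\end{lemma}

\begin{proof}
We may assume $h_0(u)>0$. Give $L_\RR^n$ a Euclidean structure and let $\Lambda=\oo_L^n$. For a rational subspace $E$, let $\Delta(E)$ be the covolume of $E\cap\Lambda$ in $E$. Consider the rational subspaces
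\[
E_0=L_\RR u\ \subset\ E_1=\Big\{y:\sum_ic_iu_i^{-1}y_i=0\Big\}.
\]
The map $x\mapsto xu$ identifies $L_\RR/\oo_L$ with $E_0/(E_0\cap\Lambda)$. We have $x\in\mathcal E$ exactly when $\|xu+y\|\le C_0$ for some $y\in E_1\cap\Lambda$. Each class of $y$ modulo $E_0\cap\Lambda$ contributes measure at most $C/\Delta(E_0)$, and it contributes only if $y$ is within a bounded distance of $E_0$.

Let $E\subset E_1$ be spanned by $E_0$ and the contributing $y$. The projection of $E\cap\Lambda$ to $E/E_0$ has covolume $\Delta(E)/\Delta(E_0)$. It contains a spanning set of bounded vectors, so it has a fundamental domain of bounded diameter. Hence at most $C\Delta(E_0)/\Delta(E)$ classes contribute, and $\mathcal E$ has measure at most $C/\Delta(E)$.

Let $l=\dim E$, so that $0<l<dn$. By Minkowski's theorem, $E\cap\Lambda$ contains $y\ne0$ with $\|y\|\le C\Delta(E)^{1/l}$. It satisfies $\sum_i(c_iy_i)u_i^{-1}=0$. Theorem \ref{th:unit} gives
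\begin{equation}\label{eq:primal}
\log\Delta(E)+C\log M\ge(1-\epsilon)\,l\,\mu(u^{-1}).
\end{equation}
Now use the pairing $\operatorname{Tr}_{L/\QQ}\sum_iy_iy_i'$. The annihilator of $E$ in the dual lattice of $\Lambda$ has rank $dn-l$ and covolume at most $C\Delta(E)$. A fixed integer multiple of the dual lattice lies in $\Lambda$. So there is $0\ne y'\in\Lambda$ annihilating $E$, with $\|y'\|\le C\Delta(E)^{1/(dn-l)}$. Since $y'$ annihilates $E_0$, we have $\sum_iy_i'u_i=0$. Theorem \ref{th:unit} gives
\begin{equation}\label{eq:dual}
\log\Delta(E)+C\log M\ge(1-\epsilon)(dn-l)\,\mu(u).
\end{equation}
Divide \eqref{eq:primal} by $\mu(u^{-1})$, divide \eqref{eq:dual} by $\mu(u)$, and add. By Lemma \ref{le:mu},
\[
\log\Delta(E)+C\log M\ge(1-\epsilon)\,d\,h_0(u).\qedhere
\]
\end{proof}

\subsection{Correlations with fixed central frequencies}
Assume that some $\alpha(z)$ is ergodic. In proving Theorem \ref{th:high} we may take all $z_i$ in a fixed subgroup $q\ZZ^\ell$. Indeed, the remainders modulo $q$ can be absorbed into the $f_i$, and they change $\Theta$ and $\Theta_1$ by bounded amounts. So we assume from now on that every eigencharacter of finite order is trivial.

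Put $A_i=d\alpha(z_i)$ and $e(t)=\exp(2\pi\sqrt{-1}\,t)$. Let $\lambda\in\n_k^*$ be integral on $\log(\Gamma\cap N_k)$. We say that $f$ has \emph{central frequency} $\lambda$ if $f(\exp(Z)x)=e(\lambda(Z))f(x)$ for all $Z\in\n_k$.

\begin{proposition}\label{pr:central}
Let the smooth functions $f_i$ have central frequencies $\lambda_i$, not all zero. Put $M=2+\max_i|\lambda_i|$ and $F=\prod_if_i\circ\alpha(z_i)$. For $r>0$ and $0<\epsilon<1$,
\[
\Big|\int_\X F\,d\varrho\Big|\le M^C\Big(e^{-r\Theta(\zz)}+\delta\,e^{-\frac12(1-\epsilon)\Theta_1(\zz)}\Big)\prod_i\|f_i\|_{C^{D+1}} .
\]
\end{proposition}

\begin{proof}
The integral vanishes unless
\begin{equation}\label{eq:zero}
\sum_i\lambda_i\circ A_i=0\quad\text{on }\n_k,
\end{equation}
so we assume this. On the complexifications of $\n_k$ and $\n_{k-1}/\n_k$ (the latter if $k\geq2$), fix ordered bases over $K$ that consist of generalized eigenvectors and make the action upper triangular.

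\emph{Step 1: frequencies that move.}
This step follows \cite[\S5]{BV}. Suppose that some $\lambda_i$ is nonzero on the generalized eigenspace of a nontrivial eigencharacter $\theta$. Let $\omega$ be the first basis vector of that space on which some $\lambda_i$ is nonzero. Then \eqref{eq:zero} gives $\sum_i\lambda_i(\omega)\theta(z_i)=0$. After multiplication by a fixed integer, the coefficients $\lambda_i(\omega)$ lie in $\oo_K$ and have all conjugates bounded by $CM$. For $u=(\theta(z_i))_i$ we have $\mu(u)\ge\Theta(\zz)/(Dn)$. So Theorem \ref{th:unit} gives $e^{r\Theta(\zz)}\le M^C$, and the trivial bound on the integral suffices.

We may now assume that all $\lambda_i$ vanish on these eigenspaces. Then the trivial character occurs on $\n_k$. So $\delta=1$, and $k\ge2$ by ergodicity.

\emph{Step 2: reduction to a level set.}
Let $V=\n/\n_2$ and $V'=\n_{k-1}/\n_k$. A bar denotes the image in $V$ of an element of $N$, or the image in $V'$ of an element of $N_{k-1}$. The forms $B_i(x,y)=\lambda_i([x,y])$ on $V\times V'$ are not all zero. By \eqref{eq:zero},
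\begin{equation}\label{eq:B}
\sum_iB_i(A_ix,A_iy)=0 .
\end{equation}
Fix a chain $0=V_0\subset V_1\subset\dots\subset V$ of rational invariant subspaces with $\QQ$-irreducible quotients. Fix a basis of the lattice $V_\ZZ=\bar\Gamma$ adapted to it, and let $\{x\}$ be the coordinatewise fractional part in this basis. Define
\[
\Xi:V/V_\ZZ\to(V')^*,\qquad \Xi(x)=\sum_iB_i(\{A_ix\},A_i\,\cdot\,).
\]
Let $\beta\le1$ be the supremum of the Haar measures of the level sets of $\Xi$. We claim that
\begin{equation}\label{eq:beta}
\Big|\int_\X F\,d\varrho\Big|\le C\beta^{1/2}\prod_i\|f_i\|_{C^{D+1}} .
\end{equation}

Given $g\in N$, write $A_ig=g_i\gamma_i$, where $\gamma_i\in\Gamma$, $g_i$ lies in a fixed compact set, and $\bar g_i=\{A_i\bar g\}$. For $y\in N_{k-1}$ we have $\gamma_iy=\exp([\log\gamma_i,\log y])\,y\gamma_i$. Therefore
\begin{equation}\label{eq:phase}
F(gy\Gamma)=e\Big(\sum_iB_i(\bar\gamma_i,A_i\bar y)\Big)\prod_if_i(g_iA_i(y)\Gamma).
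\end{equation}
The first factor is a character of $N_{k-1}$ that is trivial on $\Gamma\cap N_{k-1}$. By \eqref{eq:B}, it equals $e(-\Xi(\bar g)(\bar y))$.

If $k\ge3$, then $N_{k-1}/(\Gamma\cap N_{k-1})$ is a torus. The functions $\phi_i(y)=f_i(g_iy\Gamma)$ on it satisfy
\[
|\hat\phi_i(\xi)|\le C(1+|\xi|)^{-D-1}\|f_i\|_{C^{D+1}},
\]
uniformly in $g$. Expand them in Fourier series and average \eqref{eq:phase} over $y$. Only the tuples with $\sum_i\xi_i\circ A_i=\Xi(\bar g)$ survive. For a given tuple $(\xi_i)$, this happens on a set of $g\Gamma$ of measure at most $\beta$. Integrating over $g\Gamma$ and summing over the tuples gives \eqref{eq:beta}, even with $\beta$ in place of $\beta^{1/2}$.

If $k=2$, then $F$ descends to $V/V_\ZZ$ by \eqref{eq:zero}, and
\[
\Big|\int F\Big|^2=\iint F(\bar g+\bar y)\overline{F(\bar y)}\,d\bar y\,d\bar g .
\]
By \eqref{eq:phase}, the integrand is $e(-\Xi(\bar g)(\bar y))\prod_i\phi_i(A_i\bar y)$, where now $\phi_i(\bar y)=f_i(g_iy\Gamma)\overline{f_i(y\Gamma)}$. These are functions on $V/V_\ZZ$ with $C^{D+1}$ norm at most $C\|f_i\|_{C^{D+1}}^2$. The same Fourier expansion bounds the double integral by $C\beta\prod_i\|f_i\|^2_{C^{D+1}}$. This proves \eqref{eq:beta}.

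\emph{Step 3: reduction to one number field.}
It remains to show that $\beta\le M^Ce^{-(1-\epsilon)\Theta_1(\zz)}$. Let $l$ be the least index such that some $B_i$ is nonzero on $V_l\times V'$. Let $\omega$ be the first basis vector of $V'\otimes\CC$ such that some $B_i(\cdot,\omega)$ is nonzero on $V_l$, and denote its eigencharacter by $\theta^{-1}$.

By the assumption made after Step 1, $B_i(\cdot,\omega)$ vanishes on every generalized eigenspace of $V\otimes\CC$ other than that of $\theta$. So $\theta$ occurs on $V_l/V_{l-1}$. This quotient is $\QQ$-irreducible, so its rational points form a one-dimensional vector space over the field $L$ generated by the values of $\theta$. Thus there is a surjective linear map $\iota:V_l\to L_\RR$, with kernel $V_{l-1}$, such that
\[
\iota(V_l\cap V_\ZZ)\subset\oo_L,\qquad \iota\circ A_i=u_i\,\iota,\qquad\text{where } u_i=\theta(z_i).
\]
We fix $\iota$ in advance for each of the finitely many pairs $(l,\theta)$. Let $\iota_0:V_l\to\CC$ be its component at the given embedding $L\subset\CC$.

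The character $\theta$ is simple on $V_l/V_{l-1}$. Hence $B_i(\cdot,\omega)=c_i\iota_0$ on $V_l$, with the $c_i$ not all zero. After multiplying $\omega$ by a fixed integer, we have $c_i\in\oo_K$ and $\|(c_i)\|\le CM$. By the choice of $\omega$,
\begin{equation}\label{eq:c}
B_i(A_ix,A_i\omega)=c_i\,\iota_0(x)\qquad(x\in V_l).
\end{equation}
So \eqref{eq:B} gives $\sum_ic_i=0$.

Suppose that $\Xi(x_0+x)=\Xi(x_0)$, where $x_0\in V$ and $x\in V_l$. Since our basis is adapted to $V_l$,
\[
\{A_i(x_0+x)\}-\{A_ix_0\}=A_i(x+m_i)\qquad\text{for some } m_i\in V_l\cap V_\ZZ .
\]
These vectors are bounded, so $\|u_i(\iota x+\iota m_i)\|\le C_0$. Evaluating $\Xi(x_0+x)-\Xi(x_0)=0$ at $\omega$ and using \eqref{eq:c}, we get $\sum_ic_i\,\iota m_i=0$.

Replace each $c_i$ by $\operatorname{Tr}_{K/L}(\zeta c_i)$, where $\zeta$ is taken from a fixed integral basis of $K$ so that the traces are not all zero. This preserves both linear relations and puts the $c_i$ in $\oo_L$. Discard the indices with $c_i=0$. At least two remain. Then $\iota x$ lies in the set $\mathcal E$ of Lemma \ref{le:count} for the remaining indices.

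The map $\iota$ induces a surjective homomorphism from the subtorus $V_l/(V_l\cap V_\ZZ)$ to $L_\RR/\oo_L$, which preserves Haar measure. Moreover $[L:\QQ]\,h_0(u)\ge\Theta_1(\zz)$. By Lemma \ref{le:count}, a level set of $\Xi$ meets each coset of this subtorus in relative measure at most $M^Ce^{-(1-\epsilon)\Theta_1(\zz)}$. Fubini's theorem gives the required bound on $\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{th:high}}
We induct on the step $k$. Expand $f_i=\sum_\lambda f_{i,\lambda}$ according to central frequency. For every $p$, integration by parts gives
\[
\|f_{i,\lambda}\|_{C^{D+1}}\le C(1+|\lambda|)^{-p}\|f_i\|_{C^{D+1+p}} .
\]
For large $p$, we can therefore sum Proposition \ref{pr:central} over all nonzero tuples $(\lambda_1,\dots,\lambda_n)$. Their total contribution satisfies the asserted bound.

If $k=1$, the zero tuple contributes $\prod_i\int f_i\,d\varrho$, and we are done. If $k\ge2$, it contributes the integral of $\prod_if_{i,0}\circ\alpha(z_i)$ over the nilmanifold $N/N_k\Gamma$ of step $k-1$, and $f_{i,0}$ has the same mean as $f_i$. Passing to this factor does not decrease $\Theta$, does not change $\Theta_1$, and does not increase $\delta$. The inductive hypothesis finishes the proof. \qed

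\subsection{Proof of Corollary \ref{cor:high}}
Suppose that $\theta$ is injective. Then $\theta(z)$ is a root of unity only for $z=0$. So the logarithmic embedding of the unit group maps $\ZZ^\ell$ injectively onto a discrete group. By \eqref{eq:entropy}, $h_\theta$ is then comparable to a norm on $\RR^\ell$.

In part (2) it follows that $\Theta$, $\Theta_1$ and $\min_{i\ne j}\|z_i-z_j\|$ are comparable. It suffices to take $r$ large in Theorem \ref{th:high}.

For part (1), the third condition says that all eigencharacters are injective. Then every nonzero element is ergodic, $\delta=0$, and $\Theta(\zz)\ge c\min_{i\ne j}\|z_i-z_j\|$ for some $c>0$. So Theorem \ref{th:high} gives the first condition, which implies the second. If the second holds, then each $\alpha(z)$ with $z\ne0$ is ergodic and $2$-mixing at every rate. By Theorem \ref{th:two}(2), $\kappa(\alpha(z))=\infty$, which is the third condition. \qed

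\appendix
\section{Proof of Lemma \ref{le:mu}}\label{app}

Write $h_0=h_0(u)=h_0(u^{-1})$.

\emph{Step 1: a set $G$ of $t\ge2$ indices satisfies}
\begin{equation}\label{eq:G}
\frac{t-1}{h_G(u)}+\frac{t-1}{h_G(u^{-1})}\le\frac t{h_0}.
\end{equation}
Fix an embedding $\varsigma$ and put $x_i=\log|\varsigma u_i|$ for $i\in G$. Let $x^+$, $x^-$ and $\bar x$ be the maximum, minimum and mean of these numbers. Put $p=x^+-\bar x$ and $q=\bar x-x^-$. For $y,y'\in[0,1]$ we have $(y-y')_+\le y(1-y')$. Rescaling gives
\[
(x_i-x_j)_+\le\frac{(x_i-x^-)(x^+-x_j)}{p+q},
\qquad\text{and so}\qquad
\frac1{t^2}\sum_{i,j\in G}(x_i-x_j)_+\le\frac{pq}{p+q}.
\]
Here the fractions are read as $0$ if $p=q=0$.

Now average over $\varsigma$. Each $x_i$ has average $0$, because $u_i$ is a unit. So the averages of $p$, $q$ and $(x_i-x_j)_+$ are $h_G(u)$, $h_G(u^{-1})$ and $h(u_i/u_j)$. The function $pq/(p+q)$ is concave. Hence
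\[
\frac{t-1}t\,h_0\le\frac{h_G(u)\,h_G(u^{-1})}{h_G(u)+h_G(u^{-1})},
\]
which is \eqref{eq:G}.

\emph{Step 2: conclusion.}
Let $I$ and $J$ attain the minima defining $\mu(u)$ and $\mu(u^{-1})$. Put $G=I\cap J$ and $t=|G|$. We must bound
\[
\Sigma=\frac{|I|-1}{h_I(u)}+\frac{|J|-1}{h_J(u^{-1})}.
\]
Both denominators are at least $h_0$. If $t\le1$, this gives $\Sigma\le(|I|+|J|-2)/h_0\le n/h_0$. If $t\ge2$, the denominators are also at least $h_G(u)$ and $h_G(u^{-1})$, respectively. Then \eqref{eq:G} gives
\[
\Sigma\le\frac{t-1}{h_G(u)}+\frac{t-1}{h_G(u^{-1})}+\frac{|I|+|J|-2t}{h_0}\le\frac{|I\cup J|}{h_0}\le\frac n{h_0}.
\]
This proves the lemma. \qed

\end{document}
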